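\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Atypical separations of two continuum directed polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Directed polymers in a random environment are localized: two paths sampled in the same environment are a bounded distance apart at a typical time. At atypical times, however, they follow different routes, and it has been open how far apart they get over their whole length $T$. For the continuum directed random polymer, we show that the largest distance is $T^{1/2}$ up to powers of $\log T$. The narrowest corridor containing the polymer therefore has diffusive width, in contrast with both the width $1$ seen at a typical time and the distance $T^{2/3}$ over which the corridor wanders. For the semi-infinite polymer, we also show that, up to logarithms, the two paths make $T\ell^{-4/3}$ excursions of duration at least $\ell$ away from each other, and that the longest lasts for time $T^{3/4}$. This agrees with the droplet theory of Fisher, Huse and Hwa. The proof builds on Bhatia's analysis of the Busemann difference profile near a point of a geodesic.
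\end{abstract}
\maketitle

\section{Introduction}

In a planar random geometry, geodesics merge into a few highways. The corresponding phenomenon at positive temperature is localization: given the environment, a directed polymer concentrates around a favourite route. Much of the mathematical theory of polymers is devoted to making this precise (see \cite{Com17}). The known results are of two kinds. Some describe the polymer at one fixed time \cite{CN16,DZa,DGL23}. Others show that it overlaps with a few favourite paths for a large fraction of the time \cite{CC13,BC20,Bat21}. Both kinds disregard a sparse set of times, and so they leave open a basic question: \emph{how wide must a corridor be to contain the entire polymer?} In this paper we answer it, up to logarithms, for the continuum directed random polymer.

We first recall the model \cite{AKQ14}. Let $\xi$ be space-time white noise, and let $Z(x,s;y,t)$ solve
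\[
\partial_tZ=\tfrac12\partial_y^2Z+Z\xi,\qquad Z(x,s;\cdot,s)=\delta_x .
\]
Given $\xi$ and a measure $\varphi$ on $\RR$, the polymer measure $\mu$ is the law of the continuous path $X$ with $X_0=0$ such that, for $0<t_1<\dots<t_k<T$, the vector $(X_{t_1},\dots,X_{t_k},X_T)$ has law proportional to
\[
Z(0,0;x_1,t_1)Z(x_1,t_1;x_2,t_2)\cdots Z(x_k,t_k;y,T)\,dx_1\cdots dx_k\,\varphi(dy).
\]
The choices $\varphi=\delta_0$ and $\varphi(dy)=dy$ give the \emph{point-to-point} and \emph{point-to-line} polymers. The choice $\varphi(dy)=e^{B(y)}dy$, with $B$ an independent two-sided Brownian motion, gives the restriction to $[0,T]$ of the \emph{semi-infinite} polymer (see Section \ref{ss:objects}). Throughout, $X$ and $X'$ are two \emph{replicas}, that is, independent samples from the same $\mu$. We write $\PP$ for the joint law of the environment and the replicas.

The question above concerns a sparse set of exceptional times along a path that is itself chosen by the environment. A problem of this type was solved at zero temperature by Bhatia \cite{Bha22}, who showed that the atypical stars on a directed landscape geodesic have dimension $1/3$. His key idea is to detect failures of coalescence through the monotone difference of two Busemann functions, and to study this difference around a point \emph{of the geodesic} using its description by two independent Brownian motions. We carry this idea to positive temperature, where it controls how quickly the polymer forgets its past.

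\subsection{The main results}

We begin with what is known. At a fixed time, the two replicas are very close.

\begin{proposition}[\cite{DZa}]
For the point-to-point and point-to-line polymers and fixed $p\in(0,1)$, the variables $X_{pT}-X'_{pT}$ are tight as $T\to\infty$.
\end{proposition}

The distance is nevertheless heavy-tailed, as Hwa and Fisher \cite{HF94} predicted.

\begin{proposition}[\cite{DGL23}]
For the point-to-line polymer, $X_T-X'_T$ converges in law, and the limiting density decays like $|x|^{-3/2}$.
\end{proposition}

As for the whole path, it converges on the scale $T^{2/3}$ to a directed landscape geodesic \cite{DZb,Wu23}, which gives $\sup_t|X_t-X'_t|=o(T^{2/3})$. We know of no earlier result that identifies the growth exponent of this supremum, or even shows that it is positive. Our central result does so.

\begin{theorem}\label{thm:width}
For each of the point-to-point, point-to-line and semi-infinite polymers,
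\[
\lim_{T\to\infty}\PP\Big(T^{1/2}(\log T)^{-23}\le\sup_{0\le t\le T}|X_t-X'_t|\le T^{1/2}(\log T)^{2}\Big)=1 .
\]
\end{theorem}

This determines the width of the corridor. For any function $\gamma$, which may depend on the environment,
\[
\mu\big(\sup|X-\gamma|\le w\big)^2\le\mu^{\otimes2}\big(\sup|X-X'|\le2w\big).
\]
Thus, with high probability, every corridor of half-width $\frac12T^{1/2}(\log T)^{-23}$ has $\mu$-measure $o(1)$. On the other hand, the corridor of half-width $T^{1/2}(\log T)^2$ around a typical replica has $\mu$-measure $1-o(1)$. The upper bound in Theorem \ref{thm:width} is a short consequence of shear invariance. The substance of the theorem is the lower bound.

The proof also describes the atypical times. An \emph{excursion} is a maximal open interval on which $X\neq X'$. Let $\cN_T(\ell)$ be the number of excursions that begin in $[0,T]$ and have length at least $\ell$. Droplet theory \cite{FH91,HF94}, supported by the simulations in \cite{MG06}, predicts that such excursions occur at rate $\ell^{-4/3}$.

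\begin{theorem}\label{thm:exc}
There is a constant $C$ such that the following holds for the semi-infinite polymer as $T\to\infty$. Uniformly in $1\le\ell\le T^{3/4}(\log T)^{-C}$,
\[
\PP\Big((\log T)^{-C}\le\frac{\cN_T(\ell)}{T\ell^{-4/3}}\le(\log T)^{C}\Big)\to1 .
\]
Moreover, $\PP\big(\cN_T(T^{3/4}(\log T)^C)=0\big)\to1$. In particular, the longest excursion beginning in $[0,T]$ has length $T^{3/4+o(1)}$ in probability.
\end{theorem}

We have not tried to optimize the powers of $\log T$, and our method does not remove them.

\medskip\noindent\textbf{Notational comments.}
We take $T$ large and write $\lambda=\log T$ and $Y=X-X'$. The letters $c,C$ denote positive absolute constants that may change from line to line. We write $p_t$ for the heat kernel. We assume that $T$ is a power of $2$. For general $T$, one replaces the unit of time by $T2^{-\lfloor\log_2T\rfloor}\in[1,2)$, which only affects constants. For a path $x$, we write
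\[
Q_{t,m}(x)=2x_t-x_{t-m}-x_{t+m}.
\]

\section{Ideas of the proof of Theorem \ref{thm:width}}

This section is informal.

\subsubsection*{\textbf{The semi-infinite polymer as an intermediate step}}
As in \cite{Bha22}, we do most of the work with a semi-infinite path. Its position at time $s$ has density proportional to $Z(0,0;x,s)e^{\cB_s(x)}$, where the Busemann function $\cB_s$ is exactly a Brownian motion. At the end we transfer the lower bound to the finite polymers.

\subsubsection*{\textbf{Many blocks are active on average}}
Cut $[0,T]$ into blocks $[t-m,t+m]$. Shear invariance shows that $Q_{t,m}(Y)^2$ has mean exactly $4m$, even given all the noise outside the block. Since the polymer is $2/3$-H\"older on large scales, $|Q_{t,m}(Y)|$ is at most about $m^{2/3}$. Values much smaller than this contribute little to the mean. Hence the replicas separate by about $m^{2/3}$ in the block with conditional probability at least about $m^{-1/3}$, and we then call the block \emph{active}. This parallels the lower bound in \cite{Bha22}: the total response to a change of direction is fixed, and H\"older regularity limits what a single block can contribute. The expected number of active blocks is about $Tm^{-4/3}$. It is large up to $m=T^{3/4}$, where the separation is $T^{1/2}$.

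\subsubsection*{\textbf{The difference profile near a point of the polymer}}
The main difficulty is that this expectation might come from rare environments with very many active blocks. To exclude this, we show that resampling one block hardly affects the polymer a little later. Polymers started at time $s$ from $y$ and $y'$ are nearly indistinguishable after time $s+\theta^{-3}$ if the difference profile $\cD_s=\cB^\theta_s-\cB^{-\theta}_s$ is nearly constant on $[y,y']$. We need this flatness around the random point $X_s$. Rooting at $X_s$ pushes down one of the two Brownian motions that describe the profile and leaves the other untouched. This can only make flatness more likely.

With this stability in hand, we resample a block so that it becomes active. An environment with few active blocks then turns into one in which this block is among the last few active ones. Only a few blocks can have that property, so environments with few active blocks must be rare.

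\subsubsection*{\textbf{The duration of excursions}}
Suppose that the replicas are at distance $r$ at time $s$ and then stay apart for time $\theta^{-3}$. This requires two competing peaks at distance $r$, which has probability about $r^{-1/2}$. It also requires an increase of $\cD_s$ near $X_s$, which has probability at most about $\theta r^{1/2}$. We can multiply these bounds because the sum and the difference of the two Brownian motions are independent. The product $\theta$ gives the exponent in Theorem \ref{thm:exc}.

\begin{remark}
In \cite{Bha22}, a cone exit computation shows that rooting on a geodesic improves the bound $\theta r^{1/2}$ to its square. We need only the direction of this effect, which follows from a correlation inequality. Several other tools have earlier sources. The shear identity is the statistical tilt symmetry of \cite{SVBO88,FH91}, of which we use a local and conditional form. Sandwiching between two stationary profiles is used for local stationarity in \cite{BBS21} and for total variation coalescence of lattice polymers in \cite{RSS24}. Lemma \ref{lem:peak} is a Gaussian anti-concentration bound in the spirit of \cite{CCK15}, and is related to the near-maximum estimates of \cite{CHH23}. The resampling count is a switching argument of the kind used in Poisson approximation.
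\end{remark}

\section{Preliminaries}

\subsection{The relevant objects}\label{ss:objects}

\subsubsection{\textbf{The Green's function}}
Define $\chi$ by
\[
Z(x,s;y,t)=p_{t-s}(y-x)\exp\big(\chi(x,s;y,t)-(t-s)/24\big).
\]
Items (i)--(iii) below are in \cite{AKQ14,AJRS22}. Item (iv) combines the one-point tail bounds of \cite{CG20a,CG20b} with the spatial increment bound of \cite{CGH21}. For bounded $t-s$, it also follows from the moment bounds of \cite{AJRS22}.

\begin{proposition}\label{prop:Z}
\begin{enumerate}
\item[(i)] The field $Z$ is continuous and positive and satisfies the Chapman--Kolmogorov equation. The kernel $Z(\cdot,s;\cdot,t)$ is determined by the noise in the time interval $(s,t)$ and has mean $p_{t-s}$.
\item[(ii)] For fixed $s<t$ and $a,b\in\RR$, the fields $\chi(x+a,s;y+b,t)$ and $\chi(y,s;x,t)$ have the same law as $\chi(x,s;y,t)$, as processes in $(x,y)$.
\item[(iii)] For $y<y'$, the ratio $Z(y',s;z,t)/Z(y,s;z,t)$ is nondecreasing in $z$.
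\item[(iv)] For $t-s\ge1$ and $u>0$,
\[
\PP\Big(\sup_{y\in[0,1]}|\chi(0,s;y,t)|>u(t-s)^{1/3}\Big)\le Ce^{-cu}.
\]
\end{enumerate}
\end{proposition}

Given the environment, the polymer is a continuous Markov process and satisfies the Karlin--McGregor formula \cite{AJRS22}. Thus, if $U$ and $U'$ are independent polymers started at time $s$ from $y<y'$, the probability that they do not meet by time $t$ equals
\begin{equation}\label{eq:KM}
P(U_t<U'_t)-P(U_t>U'_t)\le2\,d_{\mathrm{TV}}(U_t,U'_t).
\end{equation}

\subsubsection{\textbf{The Busemann process}}

\begin{proposition}[\cite{JRS22,GRSS25}]\label{prop:B}
For each fixed $\alpha\in\RR$ there is a continuous field $\cB^\alpha_t(x)$, defined up to one additive constant, such that for $s<t$,
\[
e^{\cB^\alpha_s(y)}=\int Z(y,s;z,t)e^{\cB^\alpha_t(z)}\,dz .
\]
For fixed $t$, the increments of $\cB^\alpha_t$ are determined by the noise after time $t$ and form a standard two-sided Brownian motion with drift $\alpha$. For $\theta>0$, up to additive constants,
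\begin{equation}\label{eq:horizon}
\big(\cB^0_t(x),\cB^\theta_t(x)\big)_{x\in\RR}\overset{d}{=}\Big(B(x),\ B(x)+\log\int_{-\infty}^xe^{B'(u)-B(u)}du\Big)_{x\in\RR},
\end{equation}
where $B$ and $B'$ are independent standard two-sided Brownian motions with drifts $0$ and $\theta$.
\end{proposition}

Let $P^\alpha_{y,s}$ be the law of the Markov path started from $(y,s)$ with transition densities
\[
Z(y,s;z,t)\,e^{\cB^\alpha_t(z)-\cB^\alpha_s(y)}.
\]
The semi-infinite polymer is $\mu=P^0_{0,0}$. Reflecting the noise in space replaces $\cB^\alpha_t(x)$ by $\cB^{-\alpha}_t(-x)$.

\subsection{Some properties of polymers}

The following routine consequences of Propositions \ref{prop:Z} and \ref{prop:B} are proved in the appendix.

\begin{lemma}\label{lem:reg}
Fix $\theta\in(0,1]$. Below, $0\le s<t\le3T$ are integers and $\alpha\in\{0,\pm\theta\}$.
\begin{enumerate}
\item[(a)] For each $R\ge T$, with probability at least $1-R^{-200}$, for all $s,t,\alpha$ and all $x,y\in\RR$,
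\begin{align*}
|\chi(x,s;y,t)|&\le C(t-s)^{1/3}\log(R+|x|+|y|),\\
|\cB^\alpha_t(y)-\cB^\alpha_t(x)-\alpha(y-x)|&\le C(1+|y-x|)^{1/2}\log(R+|x|+|y|).
\end{align*}
We call the environment \emph{regular} if these bounds hold with $R=T$.
\item[(b)] In a regular environment, for all $s,t,\alpha$ and $|y|\le T^2$,
\[
P^\alpha_{y,s}\big(|X_t-y-\alpha(t-s)|>\lambda(t-s)^{2/3}\big)\le T^{-200}.
\]
The same holds, with $\alpha=0$, for the point-to-line polymer from $(y,s)$ to time $t$.
\item[(c)] For each of the three polymers, with probability at least $1-T^{-100}$, on every interval $[j,j+1]\subset[0,T]$ with $j\in\ZZ$ the path stays within $\lambda$ of its linear interpolation. For the semi-infinite polymer, $[0,T]$ may be replaced by $[0,3T]$.
\item[(d)] For the semi-infinite polymer, with probability at least $1-T^{-99}$, we have $|X_t-X_s|\le\lambda(t-s)^{2/3}$ for all $s,t$, and $|X_v-X_u|\le C\lambda(1+|v-u|)^{2/3}$ for all real $u,v\in[0,3T]$. Also, $\EE X_t^4\le CT^4$.
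\end{enumerate}
\end{lemma}

Next is the shear identity.

\begin{lemma}\label{lem:shear}
Consider any of the three polymers. Let $[t-m,t+m]\subset[0,T]$ with $m\ge1$, and let $\cO$ be generated by the noise outside this time interval. Then
\[
\EE\big[Q_{t,m}(Y)^2\,\big|\,\cO\big]=4m .
\]
Moreover, $\EE Y_T^2\le2T$.
\end{lemma}

\begin{proof}
Write $Q=Q_{t,m}(X)$. There are $\cO$-measurable measures $f$ and $g$ such that the triple $(X_{t-m},X_t,X_{t+m})=(x,z,y)$ has law
\[
\cZ_0^{-1}f(dx)\,Z(x,t-m;z,t)\,Z(z,t;y,t+m)\,dz\,g(dy).
\]
Let $\cZ_a$ be the normalizing constant obtained on replacing $z$ by $z+am$ in the two occurrences of $\chi$, leaving the heat kernels unchanged. Completing the square gives
\[
p_m(z-x)p_m(y-z)e^{a(2z-x-y)}=e^{a^2m}p_m(z-am-x)p_m(y-z+am).
\]
Substituting $z+am$ for $z$, we obtain
\[
\psi(a):=\log\int e^{aQ}d\mu=a^2m+\log\cZ_a-\log\cZ_0 .
\]
The same substitution shows that $\psi''(a)$ is the variance of $Q$ for the polymer built from the shifted fields $\chi$. By Proposition \ref{prop:Z}(i) and (ii), the conditional law of $(\cZ_a,\psi''(a))$ given $\cO$ does not depend on $a$.

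The variable $\log\cZ_0$ is conditionally integrable. Indeed, $\EE[\cZ_0\mid\cO]<\infty$, and by Jensen's inequality $\log\cZ_0$ is at least an $\cO$-measurable constant plus an $\cO$-measurable average of $\chi(x,t-m;y,t+m)$. Hence $\EE[\psi(a)\mid\cO]=a^2m$. Now take conditional expectations in
\[
\psi(1)+\psi(-1)=\int_{-1}^1(1-|a|)\psi''(a)\,da .
\]
This gives $\EE[\Var_\mu Q\mid\cO]=2m$, and $Q_{t,m}(Y)$ is the difference of two independent copies of $Q$.

For the point-to-point polymer, $Y_T=0$. In the other two cases, $\varphi(dz)=e^{b(z)}dz$, where $b$ is zero or a Brownian motion independent of the noise in $(0,T)$. Tilt by $e^{aX_T}$ and substitute $z+aT$ for $z$. Since $b$ has stationary centred increments, the same argument gives $\EE\log\int e^{aX_T}d\mu=a^2T/2$ and then $\EE\Var_\mu X_T=T$.
\end{proof}

\subsection{The difference profile}

Difference profiles were introduced in \cite{BGH21}. For $\theta>0$, we set
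\[
\cD^+_s=\cB^\theta_s-\cB^0_s,\qquad\cD^-_s=\cB^0_s-\cB^{-\theta}_s,\qquad\cD_s=\cD_s^++\cD_s^- .
\]
These functions are nondecreasing, by \eqref{eq:horizon} and reflection. The first lemma shows that flatness of $\cD_s$ forces loss of memory.

\begin{lemma}\label{lem:sand}
Let $s\in[0,2T]$ and $\ell\in[64\lambda^3,T]$ be integers, let $\theta=4\lambda\ell^{-1/3}$, and suppose that the environment is regular. Let $|y|\le2T$ and $y<y'\le y+\lambda\ell^{2/3}$. Put
\[
J=[y-2\lambda\ell^{2/3},\,y+2\lambda\ell^{2/3}],\qquad\rho(z)=\log\frac{Z(y',s;z,s+\ell)}{Z(y,s;z,s+\ell)} .
\]
Then
\begin{equation}\label{eq:osc}
\max_J\rho-\min_J\rho\le\cD_s(y')-\cD_s(y)+T^{-100}.
\end{equation}
Moreover, the laws of $(X_u)_{u\ge s+\ell}$ under $P^0_{y,s}$ and $P^0_{y',s}$ are at total variation distance at most $\cD_s(y')-\cD_s(y)+T^{-99}$.
\end{lemma}

\begin{proof}
Write $J=[z_-,z_+]$. By Lemma \ref{lem:reg}(b), up to probability $T^{-200}$, we have $X_{s+\ell}\ge z_+$ under $P^\theta_{y,s}$ and $X_{s+\ell}\le z_-$ under $P^{-\theta}_{y',s}$. Since $\rho$ is nondecreasing,
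\begin{align*}
e^{\cB_s^\theta(y')-\cB_s^\theta(y)}&=E^\theta_{y,s}\,e^{\rho(X_{s+\ell})}\ge(1-T^{-200})e^{\rho(z_+)},\\
e^{\cB_s^{-\theta}(y)-\cB_s^{-\theta}(y')}&=E^{-\theta}_{y',s}\,e^{-\rho(X_{s+\ell})}\ge(1-T^{-200})e^{-\rho(z_-)} .
\end{align*}
Multiplying these proves \eqref{eq:osc}.

Under both $P^0_{y,s}$ and $P^0_{y',s}$, the point $X_{s+\ell}$ lies in $J$ up to probability $T^{-200}$. The ratio of its two densities is proportional to $e^\rho$. So the two laws conditioned on $J$ are at distance at most $\max_J\rho-\min_J\rho$. The transitions after time $s+\ell$ are the same, and the second claim follows.
\end{proof}

The next lemma is our counterpart of the estimate in \cite{Bha22} for the difference profile rooted on a geodesic.

\begin{lemma}\label{lem:flat}
Let $X$ be the semi-infinite polymer, $s\in[1,2T]$ an integer, $\theta\in[T^{-1/3},1]$ and $r\ge1$. For either sign,
\[
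\PP\big(\cD_s^\pm(X_s+r)-\cD_s^\pm(X_s-r)>T^{-20}\big)\le C\lambda\theta\sqrt r .
\]
The same bound holds with $X_s$ replaced by $0$.
\end{lemma}

\begin{proof}
By reflection it suffices to treat $\cD_s^+$, and we may assume that $r\le\theta^{-2}$. Use the representation \eqref{eq:horizon} and put $V=B'-B$. Then $X_s$ has density proportional to $e^{f+B}$, where $f=\log Z(0,0;\cdot,s)$ is independent of $(B,B')$. For a function $F$, write $F_x(u)=F(x+u)-F(x)$. We have
\begin{equation}\label{eq:ratio}
\cD^+_s(x+r)-\cD^+_s(x-r)\le\frac{\int_{-r}^re^{V_x(u)}du}{\int_{-\infty}^{-r}e^{V_x(u)}du}.
\end{equation}

Outside an event of probability $T^{-90}$, we have $|X_s|\le T$, and within $[-3T,3T]$ the function $V$ oscillates by at most $C_1\lambda\sqrt r$ on intervals of length $r$ and by at most $C_1\lambda$ on unit intervals. Here we used $\theta r\le\sqrt r$. Work off this event, and put $h=C_2\lambda\sqrt r$ with $C_2$ large.

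Suppose that $|x|\le T$ and $V_x(u_0)>h$ for some $u_0\in[-T,0]$. Then $u_0<-r$, so the right side of \eqref{eq:ratio} is at most $2r\exp(C_1\lambda\sqrt r+C_1\lambda-h)\le T^{-20}$. It therefore suffices to bound $\PP(E_{X_s})$ and $\PP(E_0)$, where
\[
E_x=\Big\{\sup_{u\in[-T,0]}\big(B'_x(u)-B_x(u)\big)\le h\Big\}.
\]
The supremum of $\sqrt2B(u)-\theta u$ over $u\ge0$ is exponential with rate $\theta$. This process is positive somewhere on $[T,\infty)$ with probability at most $Ce^{-c\theta^2T}$. Hence $\PP(E_x)=\PP(E_0)\le C\theta h$ for every fixed $x$.

It remains to root at $X_s$. Its density at $x$ is
\[
\pi_x=\Big(\int e^{f_x(u)+B_x(u)}du\Big)^{-1}.
\]
Given $f$ and $B'$, the process $B_x$ is a two-sided Brownian motion. For the pointwise order, $\one_{E_x}$ is an increasing function of $B_x$ and $\pi_x$ is a decreasing one. The covariances of $B_x$ are nonnegative, so it is positively associated \cite{Pit82}. Since $E_x$ does not involve $f$ and $\pi_x$ does not involve $B'$, we obtain
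\[
\PP(E_{X_s})=\int\EE[\one_{E_x}\pi_x]\,dx\le\int\PP(E_x)\,\EE\pi_x\,dx=\PP(E_0).\qedhere
\]
\end{proof}

\subsection{Competing peaks}

For $r\ge1$, let $I_k=[kr,(k+1)r)$ and $\widehat I_k=I_{k-1}\cup I_k\cup I_{k+1}$.

\begin{lemma}\label{lem:peak}
Let $W$ be a two-sided Brownian motion with variance parameter in $[1/2,1]$, independent of a $\sigma$-algebra $\mathcal G$. Let $f$ be a $\mathcal G$-measurable continuous function with $\int e^{W+f}<\infty$ almost surely. Let $\nu$ be the probability measure with density proportional to $e^{W+f}$, let $U$ be a sample from $\nu$, and put
\[
G_k=\log\nu(I_k)-\log\nu(\widehat I_k^{\,c}).
\]
If $1\le L\le\sqrt r/\lambda$ and $\cS\subset[-T,T]\cap\ZZ$ is $\mathcal G$-measurable, then
\[
\sum_k\PP\big(k\in\cS,\ |G_k|\le L\big)\le\frac{CL\lambda}{\sqrt r}\,\PP\Big(U\in\bigcup_{k\in\cS}\widehat I_k\Big)+T^{-100}.
\]
\end{lemma}

\begin{proof}
Let $\phi_k$ be the continuous function that equals $1$ on $I_k$, vanishes off $\widehat I_k$ and is linear on $I_{k\pm1}$. The variable $N_k=\frac r2\int\phi_k'\,dW$ is a centred Gaussian with standard deviation at least $\sqrt r/2$. It is independent of $\mathcal G$ and of the increments of $W-N_k\phi_k$. Given these, $G_k$ equals $N_k$ plus a constant.

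For a standard Gaussian $N$, any $a\in\RR$ and $0<\delta\le4/\lambda$, we have
\[
\PP(a-\delta\le N\le a)\le C\delta\lambda\,\PP(N>a)+\PP(|N|>\lambda).
\]
Indeed, if $|a|>\lambda+1$, the second term suffices. Otherwise, the density on $[a-\delta,a]$ is at most $C$ times the density at $a$, which is at most $C\lambda\PP(N>a)$. Therefore
\[
\PP(k\in\cS,\ |G_k|\le L)\le CL\lambda r^{-1/2}\,\PP(k\in\cS,\ G_k>L)+2e^{-\lambda^2/2}.
\]
If $G_k>L$, then $\nu(\widehat I_k)\ge1/2$. So the probability on the right is at most $2\PP(k\in\cS,\ U\in\widehat I_k)$. Now sum over $|k|\le T$, using that each point lies in three of the sets $\widehat I_k$.
\end{proof}

\begin{corollary}\label{cor:peak}
Let $X$ be the semi-infinite polymer, $s\in[1,2T]$ an integer, $1\le r\le T$ and $L\ge\lambda^2$. With probability at least $1-CL\lambda/\sqrt r$, there is an interval $I$ of length $3r$ with $\mu(X_s\notin I)\le e^{-L}$. In particular,
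\begin{equation}\label{eq:tail}
\PP(|Y_s|>u)\le C\lambda^3u^{-1/2},\qquad0<u\le T .
\end{equation}
\end{corollary}

\begin{proof}
We may assume that $L\lambda\le\sqrt r$. Apply Lemma \ref{lem:peak} with $W=\cB_s^0-\cB_s^0(0)$, $f=\log Z(0,0;\cdot,s)$ and $\cS=[-T,T]\cap\ZZ$. In a regular environment, $\mu(|X_s|\le T)\ge1/2$. So some $k\in\cS$ has $\nu(I_k)\ge1/(6T)$, and hence $G_k\ge-L$. Unless $|G_k|\le L$, we have $G_k>L$, and $I=\widehat I_k$ works. For \eqref{eq:tail}, which is trivial for $u<3$, take $r=u/3$ and $L=\lambda^2$.
\end{proof}

\section{Proof of Theorem \ref{thm:width} and Theorem \ref{thm:exc}}

Until the proof of Theorem \ref{thm:width} at the end of this section, we work with the semi-infinite polymer. We start with the lower bound. Let $m$ be a power of $2$, and divide $[0,T]$ into $K=T/(2m)$ blocks $[s_i-2m,s_i]$, where $s_i=2mi$. Put
\[
Q_i=Q_{s_i-m,m}(Y),\qquad w=m^{2/3}\lambda^{-4}.
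\]
Call block $i$ \emph{active} if $|Q_i|\ge w$. An active block contains a time at which $|Y|\ge w/4$. Let $N$ be the number of active blocks.

\begin{proposition}\label{prop:active}
If $1\le m\le T^{3/4}\lambda^{-18}$, then $\PP\big(N\le Tm^{-4/3}\lambda^{-3}\big)\le C/\lambda$.
\end{proposition}

The proof needs two lemmas. Fix $i\in\{1,\dots,K\}$, write $s=s_i$, and let $\cO$ be generated by the noise outside block $i$.

\begin{lemma}\label{lem:cond}
With probability at least $1-C/\lambda$,
\[
\PP(i\text{ is active}\mid\cO)\ge\eta:=\tfrac3{16}\lambda^{-2}m^{-1/3}.
\]
\end{lemma}

\begin{proof}
Put $w^*=4\lambda m^{2/3}$. By Lemma \ref{lem:reg}(d) and Cauchy--Schwarz, $\EE[Q_i^2;\,|Q_i|>w^*]\le T^{-10}$. Applying \eqref{eq:tail} at the three times that appear in $Q_i$ gives
\[
\EE[Q_i^2;\,|Q_i|<w]\le\int_0^w2u\,\PP(|Q_i|>u)\,du\le C\lambda^3w^{3/2}=Cm\lambda^{-3}.
\]
By Markov's inequality, with probability at least $1-C/\lambda$,
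\[
\EE\big[Q_i^2;\,|Q_i|\notin[w,w^*]\,\big|\,\cO\big]\le m .
\]
On this event, Lemma \ref{lem:shear} gives $3m\le(w^*)^2\,\PP(|Q_i|\ge w\mid\cO)$.
\end{proof}

Now set
\[
L=\lambda^2m^{1/3},\qquad r=\lambda^8m^{2/3},\qquad\ell=\lceil\lambda^{21}\rceil m,\qquad\theta=4\lambda\ell^{-1/3}.
\]
Call the environment $\xi$ \emph{stable} if it is regular and there is an interval $I$ of length $3r$ such that $\mu(X_s\notin I)\le e^{-L}$ and $\cD_s$ increases by at most $2T^{-20}$ on $I$. Let $\widetilde\xi$ be obtained from $\xi$ by resampling the noise in block $i$, and let $\widetilde\mu$ be its polymer measure.

\begin{lemma}\label{lem:stable}
The environment $\xi$ is stable with probability at least $1-C/\lambda$. Suppose that $\xi$ is stable and $\widetilde\xi$ is regular. Let $A$ be an event determined by the two replicas up to time $s$, and let $F$ be an event determined by them from time $s+\ell$ on. Then
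\[
\widetilde\mu^{\otimes2}(A\cap F)\ge\widetilde\mu^{\otimes2}(A)\,\mu^{\otimes2}(F)-T^{-9}.
\]
\end{lemma}

\begin{proof}
By Corollary \ref{cor:peak}, an interval $I$ with $\mu(X_s\notin I)\le e^{-L}$ exists except with probability $CL\lambda/\sqrt r=C/\lambda$. Suppose that $\cD_s$ increases by more than $2T^{-20}$ on $I$. Then, with $\mu$-probability at least $1/2$, it does so on $[X_s-3r,X_s+3r]$. By Lemma \ref{lem:flat}, this case has probability at most $C\lambda\theta\sqrt r\le C/\lambda$. This proves the first claim.

For the second, note that the law of $(X_{s-2m},X_s)$ is proportional to
\[
Z(0,0;x,s-2m)\,Z(x,s-2m;y,s)\,e^{\cB^0_s(y)}\,dx\,dy,
\]
where the first factor is read as $\delta_0$ if $i=1$. Resampling changes only the middle factor. On $[-T,T]^2$, it multiplies this factor by a number between $e^{-C\lambda m^{1/3}}$ and $e^{C\lambda m^{1/3}}$. By Lemma \ref{lem:reg}(b), both $\mu$ and $\widetilde\mu$ give the complement of this square mass at most $2T^{-200}$. Therefore
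\[
\widetilde\mu(X_s\notin I)\le2T^{-200}+2e^{C\lambda m^{1/3}}e^{-L}\le T^{-100}.
\]

After time $s$, the measures $\mu$ and $\widetilde\mu$ have the same transitions. Let $q(y,y')$ be the probability of $F$ under $P^0_{y,s}\otimes P^0_{y',s}$. Since $I\subset[-2T,2T]$ and $3r\le\lambda\ell^{2/3}$, Lemma \ref{lem:sand} shows that $q$ oscillates by at most $T^{-10}$ on $I^2$. Also, $\mu^{\otimes2}(F)$ is the average of $q(X_s,X'_s)$ under $\mu^{\otimes2}$. So $|q-\mu^{\otimes2}(F)|\le2T^{-10}$ on $I^2$. The claim follows from the Markov property of $\widetilde\mu^{\otimes2}$ at time $s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:active}]
Put $n=Tm^{-4/3}\lambda^{-3}$, so that $n\ge\lambda^{21}$. Let $A_i$ be the event that block $i$ is active. Let $F_i$ be the event that at most $n$ of the blocks contained in $[s_i+\ell,T]$ are active. Note that $\{N\le n\}\subset F_i$.

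The environment $\widetilde\xi$ has the same law as $\xi$, and the conditional expectation of $\widetilde\mu^{\otimes2}(A_i)$ given $\xi$ is $\PP(A_i\mid\cO)$. Lemmas \ref{lem:stable} and \ref{lem:cond} therefore give
\begin{align*}
\PP(A_i\cap F_i)=\EE\,\widetilde\mu^{\otimes2}(A_i\cap F_i)
&\ge\EE\big[\one_{\{\xi\text{ stable}\}}\,\mu^{\otimes2}(F_i)\,\PP(A_i\mid\cO)\big]-T^{-8}\\
&\ge\eta\big(\PP(N\le n)-C/\lambda\big).
\end{align*}
If $A_i\cap F_i$ occurs, then block $i$ is active and at most $n+\ell/m$ active blocks come after it. Thus, deterministically,
\[
\sum_{i=1}^K\one_{A_i\cap F_i}\le n+\ell/m+1\le Cn .
\]
Taking expectations gives $K\eta\,(\PP(N\le n)-C/\lambda)\le Cn$. Since $K\eta=\frac3{32}\lambda n$, the proposition follows.
\end{proof}

We turn to the upper bound on the duration of excursions.

\begin{proposition}\label{prop:apart}
For integers $s\in[0,2T]$ and $\ell\in[1,T]$,
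\[
\PP\big(X_u\ne X'_u\text{ for all }u\in[s,s+\ell]\big)\le C\lambda^6\ell^{-1/3}.
\]
\end{proposition}

\begin{proof}
We may assume that $s\ge1$ and $\ell\ge64\lambda^3$. Put $\theta=4\lambda\ell^{-1/3}$ and
\[
H^\pm=\big\{|X_s|\le T,\ |\cD_s^\pm(X_s)-\cD_s^\pm(X'_s)|>T^{-20}\big\}.
\]
By \eqref{eq:KM} and Lemma \ref{lem:sand}, the probability in question is at most
\[
\PP\big(|Y_s|>\lambda\ell^{2/3}\big)+\sum_\pm\PP\big(H^\pm,\ |Y_s|\le\lambda\ell^{2/3}\big)+T^{-10}.
\]
The first term is at most $C\lambda^3\ell^{-1/3}$ by \eqref{eq:tail}. By reflection, it remains to treat $H^+$. Lemma \ref{lem:flat} gives
\[
\PP\big(H^+,\ |Y_s|\le4\lambda^6\big)\le C\lambda^4\theta .
\]
We claim that, for $\lambda^6\le r\le T$,
\begin{equation}\label{eq:shell}
\PP\big(H^+,\ 4r<|Y_s|\le8r\big)\le C\lambda^4\theta .
\end{equation}
Summing over the at most $C\lambda$ relevant values $r=2^j\lambda^6$ then completes the proof.

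To prove \eqref{eq:shell}, use \eqref{eq:horizon} and write
\[
V=B'-B,\qquad W(x)=\tfrac12\big(B(x)+B'(x)-\theta x\big).
\]
Then $W$ is a Brownian motion of variance $1/2$, independent of the $\sigma$-algebra $\mathcal G$ generated by $V$ and $Z(0,0;\cdot,s)$. The law $\nu$ of $X_s$ under $\mu$ has density proportional to $e^{W+f}$, where
\[
f(x)=\log Z(0,0;x,s)+\tfrac12\big(\theta x-V(x)\big)
\]
is $\mathcal G$-measurable. The profile $\cD_s^+$ depends only on $V$, so the set
\[
\cS=\big\{k\in[-T,T]\cap\ZZ:\ \cD_s^+((k+9)r)-\cD^+_s((k-8)r)>T^{-20}\big\}
\]
is $\mathcal G$-measurable as well.

On the event in \eqref{eq:shell}, there is a $k\in\cS$ with $X_s\in I_k$ and $X_s'\notin\widehat I_k$. If $|G_k|>\lambda^2$, then $\nu(I_k)\nu(\widehat I_k^{\,c})\le e^{-\lambda^2}$. So, by Lemma \ref{lem:peak} with $L=\lambda^2$, the left side of \eqref{eq:shell} is at most
\[
\sum_k\PP\big(k\in\cS,\ |G_k|\le\lambda^2\big)+T^{-100}
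\le\frac{C\lambda^3}{\sqrt r}\,\PP\Big(X_s\in\bigcup_{k\in\cS}\widehat I_k\Big)+2T^{-100}.
\]
On the last event, $\cD_s^+$ increases by more than $T^{-20}$ on $[X_s-10r,X_s+10r]$. By Lemma \ref{lem:flat}, this has probability at most $C\lambda\theta\sqrt r$, which proves \eqref{eq:shell}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exc}]
\emph{Upper bound.} Let $3\le\ell\le T$ and $\ell'=\lfloor\ell/3\rfloor$. Every excursion counted by $\cN_T(\ell)$ contains an interval $[j\ell',(j+1)\ell']$ with $j\in\ZZ$ and $0\le j\ell'\le T+\ell'$. Proposition \ref{prop:apart} gives
\[
\EE\cN_T(\ell)\le C\lambda^6T\ell^{-4/3}.
\]
For $1\le\ell<3$ this holds as well, since $\cN_T(\ell)\le T+1$. Both upper bounds now follow from Markov's inequality.

\emph{Lower bound.} Let $1\le\ell\le T^{3/4}\lambda^{-27}$, and choose a power of two $m\in[\ell\lambda^8,2\ell\lambda^8]$. By Proposition \ref{prop:active}, with probability at least $1-C/\lambda$ there are more than $n=Tm^{-4/3}\lambda^{-3}$ active blocks. Each contains a time $t$ with $|Y_t|\ge w/4$. On the event in Lemma \ref{lem:reg}(d) for both replicas, $Y$ does not vanish on $[t,t+\ell]$, because
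\[
w\ge\lambda^{4/3}\ell^{2/3}\gg\lambda(1+\ell)^{2/3}.
\]
So every active block meets an excursion counted by $\cN_T(\ell)$.

It remains to see that these excursions are mostly distinct. Put $\ell_*=\lceil\lambda^{30}\rceil m$. If a block meets an excursion of length at least $4\ell_*$, then $Y$ has no zero on one of the two intervals of length $\ell_*$ adjacent to the block. By Proposition \ref{prop:apart}, the expected number of such blocks is at most
\[
CK\lambda^6\ell_*^{-1/3}\le Cn/\lambda .
\]
Thus, with probability at least $1-C/\lambda$, at least $n/2$ active blocks meet only excursions shorter than $4\ell_*$. Each such excursion meets at most $C\lambda^{30}$ blocks. Hence
\[
\cN_T(\ell)\ge cn\lambda^{-30}\ge T\ell^{-4/3}\lambda^{-44}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:width}]
\emph{Upper bound.} This applies to all three polymers. Expanding $Y$ by successive dyadic linear interpolation gives
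\[
\max_{t\in[0,T]\cap\ZZ}|Y_t|\le|Y_T|+\frac12\sum_{m}\max_i|Q_{(2i-1)m,m}(Y)|,
\]
where $m$ runs over $1,2,4,\dots,T/2$ and $1\le i\le T/(2m)$. By Lemma \ref{lem:shear}, for each $m$,
\[
\EE\max_i|Q_{(2i-1)m,m}(Y)|\le\Big(\sum_i\EE\,Q_{(2i-1)m,m}(Y)^2\Big)^{1/2}=\sqrt{2T}.
\]
So the maximum over integer times has mean at most $C\lambda\sqrt T$. Markov's inequality and Lemma \ref{lem:reg}(c) give the upper bound.

\emph{Lower bound for the semi-infinite polymer.} Apply Proposition \ref{prop:active} with the largest permitted $m$. With probability tending to $1$ there is an active block, and then
\begin{equation}\label{eq:semi}
\sup_{t\le T}|Y_t|\ge w/4\ge c\sqrt T\lambda^{-16}.
\end{equation}

\emph{Transfer to the finite polymers.} Let $\mu^\varphi$ be the point-to-point or point-to-line polymer, and let $\mu$ be the semi-infinite polymer in the same environment. Let $S$ be the largest power of $2$ not exceeding $T\lambda^{-12}$. We show that the total variation distance between the restrictions of $\mu^\varphi$ and $\mu$ to $[0,S]$ tends to $0$ in probability. Then \eqref{eq:semi}, with $S$ in place of $T$, gives the lower bound $c\sqrt T\lambda^{-22}$ under $\mu^\varphi$, which completes the proof.

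Given $X_S$, the two restrictions have the same conditional law. So it suffices to compare the two laws of $X_S$. Their densities are proportional to $Z(0,0;y,S)e^{\Phi(y)}$ and $Z(0,0;y,S)e^{\cB^0_S(y)}$, where
\[
\Phi(y)=\log\int Z(y,S;z,T)\,\varphi(dz).
\]
Put $\ell=T-S$, $\theta=4\lambda\ell^{-1/3}$ and $r=\lambda T^{1/6}S^{1/2}$, so that $r\le\lambda^{-5}T^{2/3}$. Suppose that the environment is regular.

By Lemma \ref{lem:reg}(a), the density of $X_S$ under $\mu^\varphi$ is a centred Gaussian density with variance in $[S/2,S]$, multiplied by a constant and by $\exp(O(T^{1/3}\log(T+|y|)))$. As $r^2/S=\lambda^2T^{1/3}$, it follows that $\mu^\varphi(|X_S|>r)=o(1)$. By Lemma \ref{lem:reg}(b), also $\mu(|X_S|>r)=o(1)$.

Let $-r\le y<y'\le r$, and define $J$ and $\rho$ as in Lemma \ref{lem:sand} with $s=S$. Write $P^\varphi_y$ for the law of the endpoint at time $T$ of the polymer started from $(y,S)$ with terminal measure $\varphi$. Both $P^\varphi_y$ and $P^\varphi_{y'}$ give $J$ mass at least $1-T^{-200}$. This holds by Lemma \ref{lem:reg}(b) in the point-to-line case, and because $0\in J$ in the point-to-point case. The identity
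\[
e^{\Phi(y')-\Phi(y)}\,P^\varphi_{y'}(J)=\int_Je^{\rho}\,dP^\varphi_y
\]
then shows that $\Phi(y')-\Phi(y)$ is within $T^{-100}$ of $[\min_J\rho,\max_J\rho]$. The same argument applies to $\cB^0_S(y')-\cB^0_S(y)$. By \eqref{eq:osc}, the oscillation of $\Phi-\cB_S^0$ on $[-r,r]$ is at most
\[
\cD_S(r)-\cD_S(-r)+3T^{-100}.
\]
By Lemma \ref{lem:flat}, this is $o(1)$ except with probability $C\lambda\theta\sqrt r\le C\lambda^{-1/2}$. The two laws of $X_S$ are therefore $o(1)$ apart with probability tending to $1$.
\end{proof}

\section{An open question}

Our results fix the exponents but not the constants. They suggest that an excursion of height at least $x$ begins at a rate proportional to $x^{-2}$, and that distant excursions are nearly independent. This leads to the following problem, which we have not solved.

\begin{problem}
For each excursion beginning at a time $t\in[0,T]$, let $H$ be the maximum of $|X-X'|$ on it. Show that the points $(t/T,\,H/\sqrt T)$ converge to a Poisson process on $[0,1]\times(0,\infty)$ with intensity $\kappa\,x^{-3}\,dt\,dx$ for some $\kappa>0$. In particular, show that $T^{-1/2}\sup_{t\le T}|X_t-X'_t|$ converges to a Fr\'echet law of index $2$.
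\end{problem}

It would also be natural to prove Theorem \ref{thm:exc} for the finite polymers. Our transfer argument reaches only the initial segment $[0,T\lambda^{-12}]$. This is enough for lower bounds, but not for the upper bound on the duration of excursions.

\section{Appendix: The proof of Lemma \ref{lem:reg}}

\begin{proof}[Proof of (a)]
Fix $s<t$ and put $F(x,y)=\log Z(x,s;y,t)$. By Proposition \ref{prop:Z}(iii), the mixed increment
\[
M(x,y)=F(x,y)-F(x,0)-F(0,y)+F(0,0)
\]
lies in $[0,M(1,1)]$ for $(x,y)\in[0,1]^2$. The mixed increment of $\log p_{t-s}(y-x)$ is $xy/(t-s)\in[0,1]$. Hence $\sup_{[0,1]^2}|\chi|$ is at most a constant times the sum of $1$, the suprema of $|\chi|$ on two sides of the square, and $|\chi|$ at its corners.

By Proposition \ref{prop:Z}(ii) and (iv), the supremum of $|\chi|$ on any fixed unit square therefore exceeds $u(t-s)^{1/3}$ with probability at most $Ce^{-cu}$. For the square with corner $(j,k)\in\ZZ^2$, take $u$ to be a large constant times $\log(R+|j|+|k|)$, and sum over $j,k,s,t$. The bound on $\cB_t^\alpha$ follows from the same union bound with Gaussian tails.
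\end{proof}

\begin{proof}[Proof of (b)]
We work on the event in (a) for a general $R\ge T$, and put $\Lambda=\log R$ and $\ell=t-s$. Under $P^\alpha_{y,s}$, the variable $u=X_t-y-\alpha\ell$ has density proportional to $\exp(-u^2/(2\ell)+\mathcal E(u))$, where
\[
|\mathcal E(u)|\le C(\ell^{1/3}+|u|^{1/2})\log(R+|u|).
\]
For $|u|\ge\Lambda\ell^{2/3}$, we have $\ell^{1/3}\le|u|^{1/2}$ and $u^2/\ell\ge\Lambda^{3/2}|u|^{1/2}$. If also $|u|\le R^2$, these give $|\mathcal E(u)|\le u^2/(8\ell)$ for large $T$. For $|u|>R^2$, the same bound follows from $\ell\le3R$. Integrating over $|u|\le1$ shows that the normalizing constant is at least $e^{-C\Lambda\ell^{1/3}}$. Thus
\[
P^\alpha_{y,s}\big(|u|>\Lambda\ell^{2/3}\big)\le C\sqrt\ell\,\exp\big(-\tfrac38\Lambda^2\ell^{1/3}+C\Lambda\ell^{1/3}\big)\le R^{-200}.
\]
Take $R=T$. The point-to-line case is the same, with $\cB_t^0$ replaced by $0$.
\end{proof}

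\begin{proof}[Proof of (c)]
Condition on the noise outside $(j,j+1)$, and write the partition function as
\[
\cZ=\iint f(dx)\,Z(x,j;y,j+1)\,g(dy).
\]
Let $\overline\cZ$ be the same integral with $Z$ replaced by the heat kernel, and let $\nu_0$ be the corresponding probability measure on $(x,y)$. By Jensen's inequality,
\[
\log(\cZ/\overline\cZ)\ge\int\chi\,d\nu_0-\tfrac1{24}.
\]
The right side has a bounded exponential moment, by Jensen's inequality and Proposition \ref{prop:Z}(ii) and (iv). So $\cZ\ge e^{-\lambda^2}\overline\cZ$ except with probability $Ce^{-c\lambda^2}$.

Let $F$ be the event that the path deviates by more than $\lambda$ from its linear interpolation on $[j,j+1]$. Averaging the unnormalized polymer measure over the noise in $(j,j+1)$ turns the path there into a Brownian bridge. For cylinder events this is Proposition \ref{prop:Z}(i), and it extends to all events. Hence the conditional mean of $\cZ\mu(F)$ is at most $2e^{-2\lambda^2}\overline\cZ$. It follows that $\PP(F)\le Ce^{-c\lambda^2}+2e^{-\lambda^2}$, and we sum over $j$.
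\end{proof}

\begin{proof}[Proof of (d)]
The bound at integer times follows from (a), (b), the Markov property and a union bound. Together with (c), it gives the bound at real times. Finally, the proof of (b) shows that $\PP(|X_t|>t^{2/3}\log R)\le2R^{-200}$ for every $R\ge T$. Integrating this tail gives the bound on the fourth moment.
\end{proof}

\end{document}
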